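# Blow-up for the critical generalized KdV equation without a smallness assumption

Claude

*Autonomous unpublished manuscript*

**Abstract.** The general theory of blow-up for $u_t+(u_{xx}+u^5)_x=0$ has been confined to data whose mass exceeds that of the soliton $Q$ by a small, unspecified amount. We prove three results without this assumption. No $H^1$ solution, of any size, blows up at the self-similar rate. Every blow-up solution with mass less than twice that of $Q$ converges to $\pm Q$ after rescaling, and this range is optimal. In the same range every solution with negative energy blows up, in finite time under a mild decay condition on the right.

## 1. Introduction

We consider real solutions of
$$u_t+(u_{xx}+u^5)_x=0,\qquad u(0)=u_0\in H^1(\mathbb R).\tag{1.1}$$
The maximal solution lies in $C([0,T);H^1)$ and conserves
$$M(u)=\int u^2,\qquad E(u)=\frac12\int u_x^2-\frac16\int u^6 .$$
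We say that $u$ *blows up* if $\|u_x(t)\|_2\to\infty$ as $t\to T\le\infty$. If $T<\infty$, scaling and the local theory give the self-similar lower bound
$$\|u_x(t)\|_2\ge c\,(T-t)^{-1/3}.\tag{1.2}$$
The soliton is $Q(x-t)$, where $Q(x)=3^{1/4}\operatorname{sech}^{1/2}(2x)$. Blow-up requires $M(u_0)\ge M(Q)$.

### Previous results

The following are known when $M(u_0)<M(Q)+\alpha_0$, for a small unspecified $\alpha_0>0$.

- Merle [13] proved that $E(u_0)<0$ implies blow-up, using the Liouville theorem of [8].
- Martel and Merle [9] proved that rescaled blow-up solutions converge weakly to $\pm Q$, and that $(T-t)^{1/3}\|u_x\|_2\to\infty$ if $T<\infty$. They expected the exclusion of the self-similar rate to extend to all $H^1$ data.
- Martel and Merle [10] proved that $T<\infty$ if $E(u_0)<0$ and $\int_x^\infty u_0^2\le Cx^{-6}$ for $x>0$.
- Martel, Merle and Raphaël [11] classified the flow near $Q$ under a weighted condition on $\int_0^\infty x^{10}u_0^2$. Further blow-up rates near $Q$ are constructed in [7, 11, 12].

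For larger masses, the blow-up results known to us are constructions of special multi-bubble solutions [1, 6]. A recent account of the subject is in [12].

### New results

**Theorem 1 (arbitrary data).** *Let $u_0\in H^1$ and suppose $T<\infty$. Then*
$$\limsup_{t\to T}\ (T-t)^{-1/3}\int_t^T\|u_x(t')\|_2^2\,dt'=\infty ,$$
*where the integral may be infinite. In particular, $\limsup_{t\to T}(T-t)^{1/3}\|u_x(t)\|_2=\infty$.*

Set $\lambda(t)=\|Q'\|_2/\|u_x(t)\|_2$.

**Theorem 2 (universality of the profile).** *Suppose $M(u_0)<2M(Q)$ and $u$ blows up at $T\le\infty$. There are a fixed sign and points $z(t)$ such that*
$$\pm\lambda(t)^{1/2}u\big(t,\lambda(t)\,\cdot+z(t)\big)\to Q\qquad\text{as }t\to T,$$
*strongly in $\dot H^1\cap L^\infty$ and weakly in $H^1$. If $T<\infty$, then $(T-t)^{1/3}\|u_x(t)\|_2\to\infty$.*

**Theorem 3 (negative energy).** *Suppose $M(u_0)<2M(Q)$ and $E(u_0)<0$. Then $u$ blows up. If in addition*
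$$\int_0^\infty\|u_0\|_{L^2(x,\infty)}\,dx<\infty,\tag{1.3}$$
*then $T<\infty$.*

The mass bound in Theorem 2 is optimal: the solution of Lan and Yuan [6] has mass $2M(Q)$ and blows up with two bubbles of equal size. Condition (1.3) allows tails $x^{-3/2-\delta}$ and improves on [10] even for small excess mass.

For $M(u_0)\ge2M(Q)$ we obtain only a limsup in Theorem 1, and we do not know whether Theorem 3 holds.

### Method

Theorem 1 follows the strategy of Escauriaza, Seregin and Šverák [2] for Navier–Stokes: rescale at a singular point, then prove backward uniqueness in an exterior region. Our Carleman inequality uses bounded weights, so it needs only a first moment. The functional behind it is related to Tao's comparison of the centres of mass and energy [15]. Kwak and Kwon [5] recently used Carleman inequalities to bound blow-up rates for the mass-critical Schrödinger equation.

For Theorems 2 and 3 we take the cumulative mass as the space variable, as in one-dimensional gas dynamics. Both the energy and the velocity of the mass are then quadratic in the density. Averaging in time therefore gives a closed differential inequality, which we analyse explicitly. Linearization around $Q$ enters only in the last assertion of Theorem 3.

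## 2. Preliminaries

We use four published results.

**(F1)** [4] Problem (1.1) is locally well posed in $H^1$, with existence time and bounds depending on the $H^1$ norm. Higher regularity persists.

**(F2)** [16] For $v\in H^1$, $\ \frac13\int v^6\le (M(v)/M(Q))^2\int v_x^2$.

**(F3)** [14] Let $J$ be an open interval and let $U$ be a smooth solution of $U_t+U_{xxx}+bU_x=0$ on $J\times\mathbb R$, with $b$ smooth. If $U=0$ on $J\times(x_0,\infty)$, then $U\equiv0$.

**(F4)** [8, Proposition 4] Let $\Lambda f=\frac12f+yf'$. If $f\in H^1$ is orthogonal in $L^2$ to $Q$ and $y\Lambda Q$, then
$$H(f):=\int 3f_y^2+(1-5Q^4+20yQ^3Q')f^2\ \ge\ c\|f\|_{H^1}^2 .$$

With $e=u_x^2-\frac13u^6$, Kato's identities [3] read
$$\frac d{dt}\int\psi u^2=\int\psi'\Big(\frac53u^6-3u_x^2\Big)+\int\psi'''u^2,\tag{2.1}$$
$$\frac d{dt}\int\psi e=-\int\psi'\big[(u_{xx}+u^5)^2+2u_{xx}^2-10u^4u_x^2\big]+\int\psi'''u_x^2 .\tag{2.2}$$
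We compute with smooth solutions and pass to $H^1$ solutions by (F1). Constants may depend on the solution.

Fix a smooth $\chi$, positive on $(-2,-1)$ and zero elsewhere, with $\int\chi^4=1$.

**Lemma 2.1.** *Let $M_1<M(Q)$. There is $\delta_0\in(0,\frac14)$ with the following property. Let $L\in C^1([t_1,t_2])$ be positive and nonincreasing, with $\int_{-2L}^{-L}u^2\le\delta_0$ on $[t_1,t_2]$. Suppose that at time $t_2$ one of the following holds:*

*(a) every interval of length $L$ in $[-2L,\infty)$ carries mass at most $\delta_0$;*

*(b) $\int_{-2L}^\infty u^2\le M_1$.*

*Then*
$$\int_{-L(t_2)}^\infty u_x^2(t_2)+\int_{t_1}^{t_2}\!\frac1L\int\chi^4\Big(\frac xL\Big)u_{xx}^2\le C\Big(\|u_x(t_1)\|_2^2+L(t_2)^{-2}+\int_{t_1}^{t_2}L^{-5}dt\Big).$$

*Proof.* Let $J$ be a unit interval, $m_J=\int_Ju^2$, and $\zeta$ a bounded Lipschitz function. The fundamental theorem of calculus gives
$$\|\zeta u^2\|_{L^\infty(J)}^2\le8m_J\int_J\zeta^2u_x^2+C_\zeta m_J^2,\qquad
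\int_J\zeta^2u^6\le8m_J^2\int_J\zeta^2u_x^2+C_\zeta m_J^3 .\tag{2.3}$$

Put $\varphi=\int_{-\infty}^x\chi^4$. We first work at a fixed time and scale so that $L=1$. Let $Y=\int\chi^2u_x^2$. Integration by parts and (2.3) give
$$Y\le\delta_0^{1/2}\|\chi^2u_{xx}\|_2+C,\qquad\int\chi^4u^4u_x^2\le(8\delta_0Y+C)Y .$$
Also $|\varphi'''|\le C\chi^2$. For small $\delta_0$, the right side of (2.2) with $\psi=\varphi$ is therefore at most $C-\int\chi^4u_{xx}^2$. By (2.3) with $\zeta=|x|^{1/2}\chi^2$, we also have $\int|x|\varphi'e\ge-C$.

Now $\partial_t[\varphi(x/L)]=-\frac{|\dot L|}{L}\,|x/L|\,\varphi'(x/L)$. Undoing the scaling,
$$\frac d{dt}\int\varphi(x/L)e+\frac1L\int\chi^4(x/L)u_{xx}^2\le CL^{-5}+C|\dot L|L^{-3}.$$
After integrating, it remains to show that $\int\varphi e\ge c\int\varphi u_x^2-C$ at time $t_2$, again with $L=1$. The function $\sqrt\varphi$ is Lipschitz. In case (a), sum (2.3) with $\zeta=\sqrt\varphi$ over unit intervals. In case (b), write
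$$\int\varphi u^6\le\int(\sqrt\varphi\,u)^6+\int_{-2}^{-1}\varphi u^6,$$
and apply (F2) to the first term and (2.3) to the second. ∎

## 3. Proof of Theorem 1

### A Carleman inequality

Let $\mathcal AW=W_s+W_{yyy}+yW_y+\frac12W$. For $a\ge1$ and $y\ge0$ put
$$k(y)=a(1+y/a^3)^{-2},\qquad\eta(y)=\exp\int_0^yk .$$
For each $a$, the weight $\eta$ is increasing and bounded.

**Lemma 3.1.** *There are absolute constants $a_0,\gamma,C>0$ with the following property. Let $W(s,y)$, $s\in\mathbb R$, be supported in $y\ge2$. Assume that $W_y$ and $y^{1/2}W$ lie in $L^\infty_sL^2_y$, and that $\sup_{s_0}\int_{s_0}^{s_0+1}\|y\mathcal AW\|_2^2\,ds<\infty$. Then for $a\ge a_0$,*
$$\iint e^{-\gamma|s|}\eta\,W_y^2\le\frac Ca\iint e^{-\gamma|s|}\eta\,y^2(\mathcal AW)^2 .$$

*Proof.* Put $f=\mathcal AW$, $\beta=y+k^2$, $w=\beta\eta$, and
$$I=\int\eta(\beta W^2-3W_y^2),\qquad N=\int\eta(W_y^2+yW^2),\qquad Z=3W_{yy}+3kW_y+\beta W.$$
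For regular $W$, integration by parts gives
$$I'=2\int\eta fZ+9\int\eta'W_{yy}^2+\int(6\eta-3w'-3\eta'''-3y\eta')W_y^2+\int(w'''+yw')W^2,$$
$$\int\eta'Z^2=9\int\eta'W_{yy}^2-\int(18kk'\eta+6kw)W_y^2+\int\big(k\beta w+3(kw)''-3(k^2w)'\big)W^2 .$$
Subtracting and using $\eta'=k\eta$, we obtain
$$I'=\int\eta\,\big(kZ^2+2fZ+c_1W_y^2+c_0W^2\big),$$
$$c_1=3+3kk'-3k'',\qquad c_0=\beta'''+(y-3k')\beta'-2k''\beta .$$
Since $|k^{(j)}|\le C_ja^{1-3j}$, on $y\ge1$ we have $c_1=3+O(1/a)$ and $c_0=y(1+O(1/a))$. Also $1/k\le4y^2/a$ there. Hence for large $a$,
$$I'\ge\frac12N-\frac4a\int\eta y^2f^2 .\tag{3.1}$$

For general $W$, mollify in $y$ at scale $\delta e^s$. This commutes with $\mathcal A$. On bounded $s$-intervals the computation applies to the mollified function: the errors from cutting off the weights at infinity vanish in the limit, because $\int yW^2<\infty$. Letting $\delta\to0$ gives (3.1) in the sense of distributions.

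Expanding $\int\eta(2W_y+kW)^2\ge0$ gives $\int\eta k^2W^2\le\int\eta(4W_y^2-2k'W^2)$. Thus $|I|\le C_1N$ with $C_1$ absolute. Multiply (3.1) by $e^{-\gamma|s|}$, with $\gamma=1/(4C_1)$, and integrate. ∎

### The contradiction argument

Suppose Theorem 1 fails. Shift time so that $T=0$, and put $\omega(t)=(-3t)^{1/3}$. For $t$ near $0$,
$$\int_t^0\|u_x\|_2^2\le C\omega(t).\tag{3.2}$$
Hence for every small $r>0$ there is a time $t$ with
$$r\le\omega(t)\le2r,\qquad\|u_x(t)\|_2\le C/r.\tag{3.3}$$

**Step 1: estimates to the right of the last singular point.** By (2.1), (F2) and (3.2), the measures $u^2(t)\,dx$ converge to a finite measure $\mu$ as $t\to0$, and
$$\Big|\int\psi u^2(t)-\int\psi\,d\mu\Big|\le C\big(\omega(t)\|\psi'\|_\infty+\omega(t)^3\|\psi'''\|_\infty\big),\qquad\psi\in C_c^\infty.\tag{3.4}$$

Take $\delta_0$ from Lemma 2.1. Then $\mu$ has an atom of mass at least $\delta_0/2$. Otherwise, by (3.4), all intervals of some fixed length would carry mass at most $\delta_0$ for $t$ near $0$. Summing (2.3) and using conservation of energy would then bound $\|u_x\|_2$. Translate so that the rightmost such atom is at $x=0$.

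For some $r_0>0$, every interval of length at most $2r_0$ in $(0,\infty)$ has $\mu$-measure at most $\delta_0/2$. By (3.4) there is $A\ge1$ such that, if $r\le r_0$ and $A\omega(t)\le2r$, every interval of length $r$ in $[r,\infty)$ carries mass at most $\delta_0$ at time $t$.

Apply Lemma 2.1(a) to $u(t,x+3r)$, with $L\equiv r$ and with $t_1$ given by (3.3) for $r/A$. For all small $r$ we get
$$\int_{2r}^\infty u_x^2(t)\le\frac C{r^2}\quad\text{if }A\omega(t)\le r,\qquad\quad
\int_{\{A\omega(t)\le r\}}\int_{5r/4}^{7r/4}u_{xx}^2\,dx\,dt\le\frac Cr .\tag{3.5}$$

**Step 2: the limit solution.** By (3.3), choose $t_n\to0$ with $\|u_x(t_n)\|_2\le C/\omega_n$, where $\omega_n=\omega(t_n)$. Let
$$u_n(t,x)=\omega_n^{1/2}u(\omega_n^3t,\omega_nx).$$
On bounded time intervals, $u_n$ is bounded in $L^\infty L^2\cap L^2H^1\subset L^6_{t,x}$, and $\partial_tu_n$ is bounded in $L^{4/3}H^{-2}$. By the Aubin–Lions lemma, a subsequence converges in $L^5_{\rm loc}$ to a distributional solution $U$ of the equation on $(-\infty,0)\times\mathbb R$. It satisfies (3.5) for all $r>0$.

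By (F1), $U\in L^\infty(J;H^1)$ on some interval $J=(-\frac13,-\frac13+\tau)$. By (3.4), $\int_{|x|\le K}u_n^2(t)\ge\mu(\{0\})-C/K$ for $t\in J$ and $K\ge1$. So $U\not\equiv0$ on $J\times\mathbb R$.

If $\psi\in C_c^\infty(0,\infty)$, then $\int\psi(x/\omega_n)\,d\mu\to0$. Thus (3.4) holds for $U$ and such $\psi$, with no $\mu$ term. Take $\psi\ge0$ equal to $x$ on $[\omega(t),K]$, with $|\psi'|\le C$ and $|\psi'''|\le C\omega(t)^{-2}$. Letting $K\to\infty$ gives, for a.e. $t$,
$$\int_{\omega(t)}^\infty xU^2(t)\le C\omega(t).$$

**Step 3: $U$ vanishes on the right.** Write $U=\omega^{-1/2}V(s,y)$, with $s=-\log\omega$ and $y=x/\omega$. Then $\mathcal AV=-(V^5)_y$. With $B=2A$, we have for a.e. $s$
$$\int_1^\infty yV^2\le C,\qquad\int_y^\infty V_y^2\le Cy^{-2},\qquad V^4(y)\le4\int_y^\infty V^2\int_y^\infty V_y^2\le Cy^{-3}\quad(y\ge B).$$
By (3.5) and a finite covering, $V_{yy}$ is bounded in $L^2([s_0,s_0+1]\times[B,B+1])$, uniformly in $s_0$.

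Let $W=\phi V$, where $\phi$ is smooth, $\phi=0$ for $y\le B$ and $\phi=1$ for $y\ge B+1$. Then $\mathcal AW=-5V^4W_y+G$, where $G$ is supported in $B\le y\le B+1$ and is uniformly locally in $L^2$. Since $yV^4$ is bounded for $y\ge B$, Lemma 3.1 absorbs the first term for large $a$. This gives
$$\iint e^{-\gamma|s|}\eta W_y^2\le C\eta(B+1),$$
with $C$ independent of $a$. As $a\to\infty$, $\eta(B+2)/\eta(B+1)\to\infty$. Hence $V_y=0$, and so $V=0$, for $y\ge B+2$.

**Step 4: conclusion.** On $J$, the function $U\in L^\infty H^1$ vanishes for $x\ge B+2$. It is smooth there by Kato's argument [3], which we recall. For each $b>0$, $w_b=e^{bx}U$ lies in $L^\infty(J;H^1)$ and solves
$$\partial_tw_b+(\partial_x-b)^3w_b=-(\partial_x-b)\,w_{b/5}^5 .$$
The linear propagator has modulus $e^{t(b^3-3b\zeta^2)}$ at frequency $\zeta$. If all $w_b$ lie in $L^\infty_{\rm loc}(J;H^m)$ with $m\ge1$, Duhamel's formula therefore puts them in $L^\infty_{\rm loc}(J;H^{m+1/2})$.

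Now (F3) gives $U\equiv0$ on $J\times\mathbb R$. This contradicts Step 2 and proves Theorem 1. ∎

## 4. The mass coordinate

Let $\kappa=2/\sqrt3$, so that $\kappa M(Q)=\pi$, and let $\ell=\kappa M(u_0)>0$. For $0<\theta<\ell$ define
$$m(t,x)=\kappa\int_{-\infty}^xu^2,\qquad\xi(t,\theta)=\min\{x:m(t,x)\ge\theta\},\qquad\rho(t,\theta)=\kappa u^2(t,\xi(t,\theta)).$$
Primes on functions of $\theta$ denote $\partial_\theta$.

The map $m$ sends $\kappa u^2dx$ to Lebesgue measure on $(0,\ell)$, and $\rho(m)=m_x$. Since $\kappa u^2(x)=\int_{-\infty}^x(2u_x/u)\,\kappa u^2$, we have $\rho\in H^1_0(0,\ell)$, with $\rho'(m)=2u_x/u$ a.e. on $\{u\ne0\}$. Thus for bounded $g$,
$$\int g\rho'^2d\theta=4\kappa\int g(m)u_x^2\,dx,\qquad\int g\rho^2d\theta=\frac43\kappa\int g(m)u^6\,dx.\tag{4.1}$$
In particular,
$$8\kappa E(u)=\int_0^\ell(\rho'^2-\rho^2)\,d\theta.\tag{4.2}$$
No sign condition on $u$ is needed. The soliton corresponds to $\rho=2\sin\theta$ on $(0,\pi)$, and (F2) becomes Wirtinger's inequality.

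For $r\in H^1$ define the distribution
$$\mathcal V[r]=\tfrac12(r^2)''-\tfrac34r'^2+\tfrac54r^2 .$$
Note that $\mathcal V[2\sin\theta]=1$. The next lemma says that $\partial_t\xi=\mathcal V[\rho]$.

**Lemma 4.1.** *Let $g\in C^{1,1}([0,\ell])$ vanish near $0$. Assume that $g$ vanishes near $\ell$, or that $\int x_+u_0^2<\infty$. Then $X_g(t)=\int_0^\ell g(\theta)\xi(t,\theta)\,d\theta$ is locally Lipschitz, and*
$$\dot X_g=\int_0^\ell\Big[-\tfrac34g\rho'^2+\big(\tfrac12g''+\tfrac54g\big)\rho^2\Big]d\theta.\tag{4.3}$$

*Proof.* By approximation we may take $g$ smooth. Finiteness of $\int x_+u^2$ is propagated by (2.1) with truncated linear weights. With $G(\theta)=\int_\theta^\ell g$, Fubini's theorem gives
$$X_g(t_2)-X_g(t_1)=\int\big[G(m(t_2,x))-G(m(t_1,x))\big]dx .$$
The equation gives $m_t+m_{xxx}=\kappa(3u_x^2-\frac53u^6)$. Hence, in distributions,
$$\partial_tG(m)=\partial_x\Big(g(m)m_{xx}-\tfrac12g'(m)m_x^2\Big)+\tfrac12g''(m)m_x^3+\kappa g(m)\big(\tfrac53u^6-3u_x^2\big).$$
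The expression under $\partial_x$ is bounded in $L^1_x$, locally in time. Integrate and use (4.1). ∎

**Lemma 4.2.** *For $b\in[\frac\pi2,\pi]$ there is a smooth $g=g_b\ge0$ on $(0,b]$ such that*
$$g(b)=g'(b)=0,\qquad\int_0^bg=b-\sin b\cos b,$$
$$g=O(\theta^{-1/2}),\qquad g'+\tfrac12g\cot\theta=O(\theta^{-1})\qquad(\theta\to0).$$
*For $0<\delta<b$ and $r\in H^1(\delta,b)$, it satisfies*
$$\int_\delta^b\Big[-\tfrac34gr'^2+\big(\tfrac12g''+\tfrac54g\big)r^2\Big]=\frac12\int_\delta^br^2-\frac34\int_\delta^bg\,(r'-r\cot\theta)^2+\frac34g(\delta)r(\delta)^2\cot\delta .\tag{4.4}$$

*Proof.* Put $\beta=1-\frac12\cos^2b$ and
$$F(\theta)=\sqrt{\sin\theta}\,\Big(\sqrt{\sin b}\,\cos b-\beta\int_\theta^b\frac{d\theta'}{\sqrt{\sin\theta'}}\Big)\le0,$$
$$f=F'=\beta+\tfrac12F\cot\theta,\qquad g=1-f .$$
Differentiation gives
$$f''+\tfrac32f'\cot\theta+f=0,\qquad g'+\tfrac12g\cot\theta=\tfrac12F+(\tfrac12-\beta)\cot\theta .$$
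We have $f(b)=1$ and $f'(b)=0$. When $b=\pi$, this holds because $F$ is an odd analytic function of $\theta-\pi$ with slope $1$. The integral of $g$ and the bounds at $0$ follow from these formulas.

On $(0,\frac\pi2]$ we have $f\le\beta\le1$. On $[\frac\pi2,b)$ we have $(f^2+f'^2)'=-3f'^2\cot\theta\ge0$, so $f^2\le1$. Thus $g\ge0$.

Finally, expand the square in (4.4), integrate the cross term by parts, and use $g''+\frac32g'\cot\theta+g=1$. ∎

The next proposition is the core of the argument. It says that a connected piece of mass less than $2M(Q)$, moving on average with one velocity, has nonnegative energy. The measure $\nu$ will record oscillations in time.

**Proposition 4.3.** *Let $0<a<2\pi$, and let $r\in H^1_0(0,a)$ be positive on $(0,a)$. Suppose that*
$$\mathcal V[r]=v+\tfrac34\nu\quad\text{on }(0,a),$$
*where $v$ is a constant and $\nu\ge0$ is a finite measure. Then*
$$\mathcal E:=\int_0^a(r'^2-r^2)+\nu((0,a))\ge0 .$$
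*If $\mathcal E=0$, then $a=\pi$, $\nu=0$ and $r$ is a multiple of $\sin\theta$.*

*Proof.* For $a\le\pi$ this is Wirtinger's inequality. Let $\pi<a<2\pi$. We show that $\mathcal E>0$.

By Cauchy–Schwarz, $r^2=o(\theta)$ at $0$, and similarly at $a$. Since $(r^2)''$ is a finite measure, $(r^2)'$ has limits at both ends, and these must vanish. Integrating the equation gives
$$\tfrac34\mathcal E=\tfrac12\int_0^ar^2-va.\tag{4.5}$$
So we may assume $v>0$.

Let $b=a/2$. Multiply the equation by $g=g_b$ and integrate over $(\delta,b)$. By (4.4) and $g\,\nu\ge0$, for a.e. $\delta$,
$$v\int_\delta^bg\le\frac12\int_\delta^br^2+\Big[-\tfrac12g\sin\theta\,\Big(\frac{r^2}{\sin\theta}\Big)'+\tfrac12\big(g'+\tfrac12g\cot\theta\big)r^2\Big]_{\theta=\delta}.$$
The second boundary term tends to $0$ with $\delta$. The function $r^2/\sin\theta$ is positive and tends to $0$, so the first boundary term is nonpositive along a sequence of admissible $\delta\to0$. Hence
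$$\tfrac12\int_0^br^2\ge v\,(b-\sin b\cos b).$$
Add the same inequality for $r(a-\theta)$. With (4.5), this gives $\frac34\mathcal E\ge-v\sin a>0$. ∎

## 5. Motion of the mass over long intervals

In Sections 5 and 6 we assume:

**(H)** $M(u_0)<2M(Q)$, and either $u$ blows up or $E(u_0)<0$.

In both cases $\lambda$ is bounded; when $E<0$ this follows from (F2). The rescaled density $R=\lambda\rho$ satisfies, by (4.1) and (4.2),
$$\int R'^2=2\pi,\qquad\int R^2=2\pi-8\kappa\lambda^2E(u_0)\ge2\pi-o(1)\quad(t\to T).\tag{5.1}$$
Wirtinger's inequality and (H) give $\pi\le\ell<2\pi$.

For $0\le\alpha\le\ell-\pi$, call $(\alpha,\alpha+\pi)$ a *window*, and set
$$S_\alpha(\theta)=2\sin(\theta-\alpha)\,\mathbf 1_{(\alpha,\alpha+\pi)}(\theta).$$
Then $\mathcal V[S_\alpha]=\mathbf 1_{(\alpha,\alpha+\pi)}$. Every window contains the nonempty interval $(\ell-\pi,\pi)$.

We use $\sigma=\int_0^t\lambda^{-2}dt'\in[0,\Sigma)$ as the time variable, where $\Sigma\le\infty$. For $g\in C_c^\infty(0,\ell)$, Lemma 4.1 gives
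$$\partial_\sigma X_g=\langle\mathcal V[R],g\rangle.\tag{5.2}$$
So $X_g$ is globally Lipschitz in $\sigma$. It extends to $\sigma=\Sigma$ if $\Sigma<\infty$.

**Proposition 5.1.** *Let $I_n=[\sigma_n,\sigma_n+L_n)\subset[0,\Sigma)$, with $\sigma_n\to\Sigma$ and $\sup_{I_n}\lambda=o(L_n)$. Along a subsequence there is a measurable $\alpha:(0,1)\to[0,\ell-\pi]$ with the following properties.*

*(i) For every $g\in C_c^\infty(0,\ell)$,*
$$\frac{X_g(\sigma_n+L_n)-X_g(\sigma_n)}{L_n}\to\int_0^1\int_{\alpha(\tau)}^{\alpha(\tau)+\pi}g\,d\theta\,d\tau .$$

*(ii) For a.e. $\tau$ and all $\theta_1,\theta_2\in(\alpha(\tau),\alpha(\tau)+\pi)$,*
$$\xi(\sigma_n+L_n\tau,\theta_2)-\xi(\sigma_n+L_n\tau,\theta_1)=o(L_n).$$

*Proof.* **Step 1: weak limits.** Put $R_n(\tau)=R(\sigma_n+L_n\tau)$. After extraction, $R_n^2\rightharpoonup P$ weak-* in $L^\infty(0,1;H^1_0)$, and
$$R_n'^2\,d\theta\,d\tau\rightharpoonup\mu_\tau(d\theta)\,d\tau\quad\text{on }[0,1]\times[0,\ell],\qquad\mu_\tau([0,\ell])=2\pi .$$
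Passing to the limit in $(R_n'-qR_n)^2\ge0$ gives $\mu_\tau\ge(qP'-q^2P)\,d\theta$ for a.e. $\tau$ and all rational $q$. So the density of $\mu_\tau$ is at least $P'^2/(4P)$ where $P>0$.

Hence, for a.e. $\tau$, the function $r=\sqrt{P(\tau)}$ lies in $H^1_0$, and $\mu_\tau=r'^2d\theta+\nu_\tau$ with $\nu_\tau\ge0$. By (5.1),
$$\int r'^2+\nu_\tau([0,\ell])=2\pi\le\int r^2.\tag{5.3}$$
Set $v_\tau=\mathcal V[r]-\frac34\nu_\tau$. For each test function $g$, we have $\langle\mathcal V[R_n],g\rangle\rightharpoonup\langle v_\tau,g\rangle$ weak-* in $L^\infty(0,1)$.

**Step 2: $v_\tau$ is locally constant on $\{r>0\}$.** Fix a smooth $h_0$, positive on $(-1,1)$ and zero elsewhere. Consider the countably many functions $h=h_0((\theta-p)/\delta)$, with $p,\delta$ rational and $J=[p-\delta,p+\delta]\subset(0,\ell)$. Define
$$D_h=-X_{h'}=\int h(m)\,dx\ge0,\qquad d_n(\tau)=D_h(\sigma_n+L_n\tau)/L_n .$$
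By (5.2) the $d_n$ are uniformly Lipschitz. After a diagonal extraction, for each $h$ they converge uniformly either to a Lipschitz function $d\ge0$ or to $d\equiv\infty$.

Since $\rho(m)=m_x$,
$$d_n(\tau)\min_JR_n(\tau)\le\frac\lambda{L_n}\int h(m)m_x\,dx=\frac\lambda{L_n}\int h\to0 .$$
The oscillation of $R_n$ on $J$ is at most $(2\pi|J|)^{1/2}$. Thus $\limsup_n\max_JR_n^2\le2\pi|J|$ whenever $d(\tau)>0$. On the set $\{d=0\}$, the derivative of $d$ vanishes a.e. So for a.e. $\tau$ and every $h$,
$$\text{either}\quad P(\tau)\le2\pi|J|\text{ on }J,\qquad\text{or}\qquad d(\tau)=0\ \text{ and }\ \langle v_\tau,h'\rangle=0.\tag{5.4}$$

Fix such a $\tau$ and a compact interval $K\subset\{r>0\}$. For all small $\delta$ and all rational $p\in K$, the second alternative holds. So the mollifications of $v_\tau'$ vanish on $K$. Hence $v_\tau$ is constant on each component of $\{r>0\}$.

**Step 3: rigidity.** Apply Proposition 4.3 on each component. By (5.3), the nonnegative numbers $\mathcal E$ of the components, together with $\nu_\tau(\{r=0\})$, have sum at most $0$. So all of them vanish.

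Every component therefore has length $\pi$. There is exactly one, since $r\ne0$ and $\ell<2\pi$. Thus $\nu_\tau=0$, and (5.3) gives $r=S_{\alpha(\tau)}$ for some $\alpha(\tau)$. Then $v_\tau$ is the indicator function of the window, which proves (i).

For (ii), cover $[\theta_1,\theta_2]$ by finitely many sets $\{h>0\}$ for which the second alternative in (5.4) holds. The distance in (ii) is bounded by a constant times the sum of the corresponding $D_h$. ∎

## 6. Proof of Theorem 2

**Proposition 6.1.** *Under (H), $\ \inf_\alpha\|R(t)-S_\alpha\|_{H^1}\to0$ as $t\to T$.*

*Proof.* Let $t_n\to T$. After extraction, $R(t_n)\to R_\infty$ weakly in $H^1_0$ and uniformly. By (5.1), $\int R_\infty'^2\le2\pi\le\int R_\infty^2$.

If all components of $\{R_\infty>0\}$ have length at most $\pi$, Wirtinger's inequality forces equality. Then $R_\infty=S_\alpha$ for some $\alpha$, and the convergence is strong. Otherwise, since $\xi'=1/\rho$ where $\rho>0$, there are $\theta_1,\theta_2\in(0,\ell)$ with
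$$\theta_2-\theta_1>\pi,\qquad\xi(t_n,\theta_2)-\xi(t_n,\theta_1)\le C\lambda(t_n).\tag{6.1}$$
We show that (6.1) is impossible. Note that $(\theta_1,\theta_2)\supset(\ell-\pi,\pi)$.

**Case $\Sigma=\infty$.** Apply Proposition 5.1 to $I_n=[\sqrt{\sigma(t_n)},\sigma(t_n))$. Let $g\in C_c^\infty(\theta_1,\theta_2)$ be nonnegative with $\int g=1$. At the left end of $I_n$ we have $X_g=o(L_n)$, because $X_g$ is Lipschitz. At the right end, $X_g=\xi(t_n,\theta_1)+O(1)$.

So the limit in (i) does not depend on $g$. It equals $1$ if $g$ is supported in $(\ell-\pi,\pi)$. It is less than $1$ if the support of $g$ has diameter greater than $\pi$. This is a contradiction.

**Case $\Sigma<\infty$.** Then $T<\infty$, since $\lambda$ is bounded, and so $\lambda\to0$. Each $X_g$ has a limit at $\Sigma$. Hence the nondecreasing functions $\xi(\sigma,\cdot)$ converge to a nondecreasing function $\xi_*$ at its points of continuity.

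By (6.1), $\xi_*$ is constant on a maximal open interval $(\beta_1,\beta_2)$ with $\beta_2-\beta_1>\pi$. Translate so that this constant is $0$. Define
$$L(\sigma)=\Sigma-\sigma,\qquad\bar\lambda(\sigma)=\sup_{\sigma'\ge\sigma}\lambda(\sigma'),\qquad\Theta=L/\bar\lambda .$$
These functions are continuous. By (1.2), $\bar\lambda\le C(T-t)^{1/3}$. So Theorem 1 gives $\limsup_{\sigma\to\Sigma}\Theta=\infty$.

*Claim.* If $\sigma_n\to\Sigma$ and $\Theta(\sigma_n)\to\infty$, then with $L_n=L(\sigma_n)$,
$$\frac{\xi(\sigma_n,\theta)}{L_n}\to\begin{cases}-1,&\beta_1<\theta<\beta_1+\pi,\\ \ \ 0,&\beta_1+\pi<\theta<\beta_2.\end{cases}\tag{6.2}$$

To prove this, apply Proposition 5.1 to $[\sigma_n,\Sigma)$, starting from any subsequence. By (i), $\xi(\sigma_n,\cdot)/L_n\to-p$ in distributions on $(\beta_1,\beta_2)$, where
$$p(\theta)=\big|\{\tau:\alpha(\tau)<\theta<\alpha(\tau)+\pi\}\big|\le1 .$$
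So $p$ is nonincreasing on this interval. As $p=1$ on $(\ell-\pi,\pi)$, we get $p=1$ a.e. on $(\beta_1,\pi)$, that is, $\alpha\le\beta_1$ a.e. By (ii), $\xi_*$ is constant on a.e. window, so $\alpha\ge\beta_1$ a.e. Thus $\alpha=\beta_1$, and monotonicity in $\theta$ gives the pointwise limits (6.2).

It remains to show that the excess mass cannot concentrate ahead of the soliton as (6.2) requires. Fix $M_1$ with $M(u_0)-M(Q)<M_1<M(Q)$, and take $\delta_0$ from Lemma 2.1. By the claim there are $\sigma_0$ and $\Theta_0$ such that
$$\int_{-2L/3}^{-L/3}u^2\le\delta_0,\qquad\int_{-2L/3}^\infty u^2\le M_1\qquad\text{whenever }\sigma\ge\sigma_0\text{ and }\Theta(\sigma)\ge\Theta_0 .$$

Take $\sigma_n\to\Sigma$ with $\Theta(\sigma_n)\to\infty$. Let $\sigma_n^-\ge\sigma_0$ be minimal such that $\Theta\ge\Theta_0$ on $[\sigma_n^-,\sigma_n]$. If $\sigma_n^->\sigma_0$, then $\Theta(\sigma_n^-)=\Theta_0$. In that case also $\lambda(\sigma_n^-)=\bar\lambda(\sigma_n^-)$, since otherwise $\bar\lambda$ would be locally constant and $\Theta$ strictly decreasing near $\sigma_n^-$. Hence $\lambda(\sigma_n^-)\ge L_n/\Theta_0$. Whether or not $\sigma_n^-=\sigma_0$, we get
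$$\|u_x(\sigma_n^-)\|_2\le C/L_n .$$
Over $[\sigma_n^-,\sigma_n]$ we also have
$$\int L^{-5}dt=\int L^{-5}\lambda^2d\sigma\le\Theta_0^{-2}\int L^{-3}d\sigma\le CL_n^{-2}.$$

Lemma 2.1(b), with $L/3$ in place of $L$, now gives $\int_{-L_n/3}^\infty u_x^2(\sigma_n)\le CL_n^{-2}$. Hence $u^2(\sigma_n,x)\le C/L_n$ for $x\ge-L_n/3$. But (6.2) places a fixed positive mass in $|x|\le o(L_n)$. This is a contradiction. ∎

**Blow-up for negative energy.** Proposition 6.1 and (5.1) give $\lambda^2E(u_0)\to0$. If $E(u_0)<0$, then $\lambda\to0$. This is the first assertion of Theorem 3.

**Convergence to $Q$.** Let $z(t)$ be a maximum point of $|u(t)|$, and put $w(t,y)=\lambda^{1/2}u(t,\lambda y+z)$. Take $t_n\to T$ with $R(t_n)\to S_\alpha$. The functions $\theta_n(y)=m(t_n,\lambda y+z)$ satisfy
$$\partial_y\theta_n=R(t_n,\theta_n)=\kappa w^2(t_n),\qquad\theta_n(0)\to\alpha+\pi/2 .$$
Since $S_\alpha$ is Lipschitz, they converge locally uniformly to the solution of $\partial_y\theta=S_\alpha(\theta)$ with $\theta(0)=\alpha+\pi/2$. That solution has $\partial_y\theta=2\operatorname{sech}2y=\kappa Q^2$.

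So $|w(t_n)|\to Q$ locally uniformly. As $Q>0$, a subsequence of $w(t_n)$ converges weakly in $H^1$ to $Q$ or to $-Q$. Since $\|w_y\|_2=\|Q'\|_2$, the convergence is strong in $\dot H^1$, and hence in $L^p$ for $2<p\le\infty$. In particular the continuous function $\int u^7(t)$ does not vanish near $T$. This fixes the sign.

Since $R$ is bounded below between $\ell/2$ and $m(t,z(t))$ for $t$ near $T$, we also have
$$|z(t)-\xi(t,\ell/2)|\le C\lambda(t).\tag{6.3}$$

**The rate.** Let $T<\infty$, and take a nonzero $h\ge0$ in $C_c^\infty(\ell-\pi,\pi)$. By Proposition 6.1, $D_h=\lambda\int h/R\,d\theta$ is comparable to $\lambda$ near $T$. Since $\mathcal V[S_\alpha]=1$ on the support of $h$,
$$\lambda^2\frac{dD_h}{dt}=-\langle\mathcal V[R],h'\rangle\to0 .$$
So $\frac d{dt}D_h^3\to0$ and $D_h\to0$. Therefore $\lambda^3=o(T-t)$. This completes the proof of Theorem 2. ∎

## 7. Blow-up in finite time

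Assume $M(u_0)<2M(Q)$, $E_0=E(u_0)<0$ and (1.3). Then $\pi<\ell<2\pi$ and $\int x_+u_0^2<\infty$. Let $\xi_0(t)=\xi(t,\ell-\pi)$, so that the mass to the right of $\xi_0$ equals $M(Q)$.

**Lemma 7.1.** *For all $t<T$,*
$$M(Q)\,\xi(t,\ell/2)\le C+\frac23\int_0^t\int_{x>\xi_0}u^6\,dx\,dt' .$$

*Proof.* Extend $g_\pi$ by zero beyond $\pi$, and put $g^\delta(\theta)=g_\pi(\ell+\delta-\theta)$. This function is $C^{1,1}$ on $[0,\ell]$. Apply (4.3), and then (4.4) to $r(\theta)=\rho(\ell+\delta-\theta)$, which vanishes at $\delta$. We get
$$\dot X_{g^\delta}\le\frac12\int_{\ell-\pi}^\ell\rho^2=\frac23\kappa\int_{x>\xi_0}u^6 .$$
By (1.3), uniformly in $\delta$,
$$X_{g^\delta}(0)\le C\int_0^\ell(\ell-\theta)^{-1/2}\xi(0,\theta)_+\,d\theta=2C\int_0^\infty(\ell-m(0,x))^{1/2}dx<\infty .$$

For $\theta<\pi$, expanding $\int_0^\theta(\rho'-\rho\cot)^2\ge0$ gives $\int_0^\theta(\rho'^2-\rho^2)\ge\rho(\theta)^2\cot\theta$. Adding the reflected inequality gives, for $\ell-\pi<\theta<\pi$,
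$$8\kappa E_0\ge\rho(\theta)^2\,\frac{\sin\ell}{\sin\theta\,\sin(\ell-\theta)} .$$
Both $E_0$ and $\sin\ell$ are negative, so $\rho^2\ge c\sin\theta\sin(\ell-\theta)$ there. Thus $\int_{\ell-\pi}^{\ell/2}d\theta/\rho\le C$, uniformly in $t$. Hence
$$X_{g^\delta}(t)\ge\big(\xi(t,\ell/2)-C\big)\int g^\delta .$$
Let $\delta\to0$ and use $\int g^\delta\to\pi=\kappa M(Q)$. ∎

We now show that a soliton with negative energy moves too fast to obey this bound for all time. Suppose $T=\infty$. Below, $o(1)$ refers to $t\to\infty$.

### Modulation

We use the decomposition of [9]. By Theorem 2, after changing the sign of $u$ if necessary, the implicit function theorem gives $C^1$ parameters, still called $\lambda$ and $z$, such that for large $t$
$$\varepsilon=\lambda^{1/2}u(t,\lambda y+z)-Q,\qquad(\varepsilon,yQ')=(\varepsilon,y\Lambda Q)=0,\qquad\|\varepsilon_y\|_2+\|\varepsilon\|_\infty\to0 .$$
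Only smallness in $L^\infty$ is needed for this, because the test functions are Schwartz. We still have $\lambda\to0$ and (6.3). With $M_0=M(u_0)-M(Q)<M(Q)$, conservation of mass reads
$$\int\varepsilon^2+2(\varepsilon,Q)=M_0.\tag{7.1}$$

Put $ds=dt/\lambda^3$, $p=\lambda_s/\lambda$, $q=z_s/\lambda-1$ and $\mathcal L=-\partial_y^2+1-5Q^4$. Then
$$\varepsilon_s=(\mathcal L\varepsilon-\mathcal R)_y+p\,\Lambda(Q+\varepsilon)+q\,(Q+\varepsilon)_y,\qquad\mathcal R=(Q+\varepsilon)^5-Q^5-5Q^4\varepsilon.\tag{7.2}$$
Testing against $yQ'$ and $y\Lambda Q$ gives
$$|p|+|q|\le C\Big(\int\varepsilon^2e^{-|y|/2}\Big)^{1/2}=o(1).$$

Let $\Phi_0$ be smooth and nondecreasing, equal to $e^y$ for $y\le-2$ and to $1$ for $y\ge-1$. For a large constant $A$, set
$$\Phi=\Phi_0(y/A),\qquad\Psi=\int_0^y\Phi,\qquad\Psi_*=-\Psi(-\infty),$$
$$\mathcal N=\int\Phi(\varepsilon_y^2+\varepsilon^2),\qquad\mathcal B=\lambda^2|E_0|+E(\varepsilon).$$
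By (F2) and (7.1), $E(\varepsilon)\ge c\|\varepsilon_y\|_2^2$ for large $t$. Expanding $\lambda^2E_0=E(Q+\varepsilon)$ gives
$$(\varepsilon,Q)=\mathcal B+O(\mathcal N).\tag{7.3}$$

### A virial estimate

This is a one-sided version of the estimate in [9, Appendix A]. Put
$$\mathcal F=\int\Psi\varepsilon^2+\Psi_*M_0=\int(\Psi+\Psi_*)\varepsilon^2+2\Psi_*(\varepsilon,Q).$$
It is finite because $\int x_+u^2<\infty$, and it is bounded below. From (7.2),
$$\begin{aligned}\frac1\lambda(\lambda\mathcal F)_s={}&-\int\Big[3\Phi\varepsilon_y^2+\big(\Phi-\Phi''-5Q^4\Phi+20Q^3Q'\Psi\big)\varepsilon^2\Big]+2\big(\varepsilon,(\Psi-y)(p\Lambda Q+qQ')\big)\\&-2\int\Psi\varepsilon\,\mathcal R_y-q\int\Phi\varepsilon^2+p\int(\Psi+\Psi_*-y\Phi)\varepsilon^2+2p\Psi_*(\varepsilon,Q).\end{aligned}$$

We have $|\Phi'|+|\Phi''|\le C\Phi/A$, while $\Phi=1$ and $\Psi=y$ for $y\ge-A$. So the first line equals $-H(\Phi^{1/2}\varepsilon)+O(\mathcal N/A)$. By (F4),
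$$H(f)\ge c\|f\|_{H^1}^2-C(f,Q)^2-C(f,y\Lambda Q)^2\qquad\text{for all }f\in H^1.$$
We can therefore fix $A$ so large that the first line is at most $-c\mathcal N+C(\varepsilon,Q)^2$.

In the second line, the first term is $O(\|\varepsilon\|_\infty\mathcal N)$ after integration by parts, and the second is $o(1)\mathcal N$. Since $|\Psi+\Psi_*-y\Phi|\le C(1+y_-)\Phi$, the third is bounded by
$$C|p|\big(\mathcal N+\|\varepsilon\|_\infty\mathcal N^{1/2}\big)=o(1)\mathcal N .$$
The last term, like $C(\varepsilon,Q)^2$, is $o(1)|(\varepsilon,Q)|$. With (7.3), for large $t$,
$$(\lambda\mathcal F)_s\le\lambda\big(-c\,\mathcal N+o(1)\mathcal B\big).\tag{7.4}$$

### The speed of the soliton

Test (7.2) against $yQ$. Since $\mathcal L(yQ)'=-2Q-2Q^5$ and $(Q',yQ)=-\frac12M(Q)$, we obtain
$$\big[M(Q)z+2\lambda(\varepsilon,yQ)\big]_s=\lambda\big[M(Q)+4(\varepsilon,Q^5)+4(\varepsilon,Q)+O(\mathcal N)\big].\tag{7.5}$$
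We claim that
$$\frac23\lambda^2\int_{x>\xi_0}u^6\le M(Q)+4(\varepsilon,Q^5)+C\mathcal N+o(1)\mathcal B.\tag{7.6}$$

Let $y_0=(\xi_0-z)/\lambda$. For a large constant $C$,
$$(Q+\varepsilon)^6-\varepsilon^6\le Q^6+6Q^5\varepsilon+CQ\varepsilon^2,$$
and the right side is nonnegative. We may therefore integrate it over all of $\mathbb R$. As $\int Q^6=\frac32M(Q)$, it remains to bound $\int_{y_0}^\infty\varepsilon^6$.

The part with $y>0$ is at most $C\mathcal N$. Suppose $y_0<0$, and let $m_0=\int_{y_0}^0\varepsilon^2$. Since $\int_{y_0}^\infty(Q+\varepsilon)^2=M(Q)$,
$$m_0\le\min\Big(|y_0|\,\|\varepsilon\|_\infty^2,\ \int_{-\infty}^{y_0}Q^2+o(1)\Big)=o(1).$$
On $[y_0,0]$ we have $\varepsilon^2\le\varepsilon(0)^2+2m_0^{1/2}\|\varepsilon_y\|_2$, and $\varepsilon(0)^2\le\mathcal N$. Hence
$$\int_{y_0}^0\varepsilon^6\le2m_0\,\varepsilon(0)^4+8m_0^2\|\varepsilon_y\|_2^2\le C\mathcal N+o(1)\mathcal B .$$
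This proves (7.6).

### Conclusion

Integrate (7.5) from a large time $s_0$, and compare with Lemma 7.1 using (6.3) and (7.6). The terms $M(Q)+4(\varepsilon,Q^5)$ cancel. With (7.3), we obtain
$$\int_{s_0}^s\lambda\mathcal B\le C(s_0)+C\int_{s_0}^s\lambda\mathcal N,$$
where the second constant does not depend on $s_0$. Integrating (7.4) gives
$$\int_{s_0}^s\lambda\mathcal N\le C(s_0)+\delta(s_0)\int_{s_0}^s\lambda\mathcal B,\qquad\delta(s_0)\to0\ \text{ as }s_0\to\infty .$$
For $s_0$ large, these two bounds show that $\int_{s_0}^s\lambda\mathcal B$ is bounded in $s$. But
$$\lambda\mathcal B\,ds\ge\lambda^3|E_0|\,ds=|E_0|\,dt .$$
This contradicts $T=\infty$ and completes the proof of Theorem 3. ∎
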